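\documentclass[11pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Invariance principle for the LQG metric]{Invariance principle for the Liouville quantum gravity metric via a replacement theorem for first passage distances}
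\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Fourier expansion of the Gaussian free field on the two-dimensional torus, and replace its coefficients by i.i.d.\ variables with mean zero, variance one and a finite moment of order larger than two, such as random signs. For light-tailed coefficients, the multiplicative chaos of this field is known to be equivalent, under a coupling, to the Liouville quantum gravity (LQG) measure. We prove the corresponding statement for the LQG \emph{metric}, for every $\gamma\in(0,2)$. Liouville first passage percolation on the non-Gaussian field converges, with the Gaussian normalization, to a geodesic metric. This metric can be coupled with the LQG metric so that the lengths of all geodesics, as well as areas, are related by a single conformal factor. Its Hausdorff dimension is $d_\gamma$, it satisfies the KPZ formula, and its blow-up at a point is the planar LQG metric. Its law is nevertheless singular to that of the LQG metric, and no coupling makes the two bi-Lipschitz equivalent. The main tool shows that replacing a dyadic block of coefficients by Gaussian ones has a polynomially small effect on distances in an arbitrary bi-H\"older background metric.
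\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent=0pt
\parskip=5pt

\section{Introduction and main results}

A Liouville quantum gravity surface carries a measure and a metric, both obtained by exponentiating a Gaussian field. Recent work shows that the measure is largely insensitive to Gaussianity. This paper is about the metric.

\subsection{Liouville quantum gravity (LQG)}
Let $h$ be a planar Gaussian free field (GFF) and $\gamma\in(0,2)$. The LQG measure $e^{\gamma h}\dd x$ is an instance of Kahane's Gaussian multiplicative chaos \cite{Kah,Ber}. The metric is harder to construct, since it involves an infimum over paths. Put $Q=2/\gamma+\gamma/2$ and $\xi=\gamma/d_\gamma$, where $d_\gamma$ is the dimension exponent of \cite{DG20}. \emph{Liouville first passage percolation} (LFPP) weights Euclidean length by $e^{\xi h_\eps}$, where $h_\eps$ is the heat kernel mollification of $h$ at scale $\eps$. It is normalized by the median $\mathfrak a_\eps$ of the crossing distance of the unit square. Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF} proved that normalized LFPP is tight. Gwynne and Miller \cite{GM21}, building on \cite{DFGPS,GM20}, proved that it converges. The limit $D_h$ is the LQG metric, and its Hausdorff dimension is $d_\gamma$ \cite{GP}.

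These proofs rely on the Markov property of the GFF, its scale invariance and the Cameron--Martin theorem. There is reason to be cautious about extending them. Even among Gaussian fields whose covariances agree up to a bounded error, the distance exponent is not universal \cite{DZ,DGo}.

\subsection{Non-Gaussian Fourier series}
Let $\T=\R^2/\Z^2$, with flat distance $|x-y|$. Choose one $k$ from each pair $\pm k\in\Z^2\setminus\{0\}$, and list the functions
\[
\frac{\cos(2\pi k\cdot x)}{\sqrt\pi\,|k|},\qquad \frac{\sin(2\pi k\cdot x)}{\sqrt\pi\,|k|}
\]
as $(\phi_j)$, writing $|j|$ for the corresponding $|k|$. Let $g=(g_j)$ be i.i.d.\ standard Gaussians, and let $a=(a_j)$ be i.i.d.\ with
\begin{equation}\label{eq:moment}
\E a_j=0,\qquad \E a_j^2=1,\qquad \E|a_j|^{2+\eta}<\infty\quad\text{for some }\eta\in(0,1].
\end{equation}
With $J_n=\{j:2^{n-1}\le|j|<2^n\}$, define for any sequence $b$
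\[
X^b_n=\sum_{j\in J_n}b_j\phi_j,\qquad S_n^b=X_1^b+\dots+X_n^b,\qquad h_b=\sum_j b_j\phi_j .
\]
We call $(b_j)_{j\in J_n}$ the $n$-th \emph{block} of $b$. The distribution $h_g$ is the GFF on $\T$, and $h_a$ has the same covariance.

Junnila \cite{Jun} constructed the multiplicative chaos of such non-Gaussian series, assuming exponential moments. Kim and Kriechbaum \cite{KK} coupled it with the Gaussian chaos so that the two measures are mutually absolutely continuous, in part of the subcritical phase. Basu Roy Chowdhury and Ganguly \cite{BG} reached the whole subcritical phase by means of a high dimensional central limit theorem. For random Euler products one can do better and couple the fields up to a continuous function \cite{SW,HKK}. This is impossible here: unless $a$ is Gaussian, $h_a-h_g\notin L^2$ under every coupling (see Section~\ref{sec:sharp}). So the theory of the LQG metric does not apply to $h_a$. To our knowledge, neither tightness nor the distance exponent of LFPP was known for this field.

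Write $u_\eps$ for the convolution of $u$ with the heat kernel at time $\eps^2/2$, which multiplies $\phi_j$ by $e^{-\pi^2\eps^2|j|^2}$. With the Gaussian constants $\xi$ and $\mathfrak a_\eps$ above, set
\[
D_b^\eps(x,y)=\mathfrak a_\eps^{-1}\inf_{P}\int_0^1e^{\xi (h_b)_\eps(P(t))}|P'(t)|\dd t,
\qquad
M_n^b(\mathrm dx)=e^{\gamma S_n^b(x)-\frac{\gamma^2}2\Var S_n^b(x)}\dd x,
\]
where $P$ runs over piecewise $C^1$ paths from $x$ to $y$ in $\T$. For $b=g$ these converge to the LQG metric $D_g$ and the LQG measure $\mu_g$ of the torus. Let $\cL$ be the set of length metrics on $\T$ that induce its usual topology. By compactness, every such metric is geodesic. We write $\norm\cdot$ for the supremum norm of a function or a metric.

\begin{theorem}[Existence of the metric]\label{thm:exist}
Let $\gamma\in(0,2)$ and assume \eqref{eq:moment}. There is a random metric $D_a\in\cL$, measurable with respect to $a$, such that $\norm{D_a^\eps-D_a}\to0$ in probability as $\eps\to0$.
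\end{theorem}

Write $\len_a$ and $\len_g$ for length in $D_a$ and $D_g$. The next result is the metric analogue of mutual absolute continuity.

\begin{theorem}[Invariance principle]\label{thm:inv}
Under the same hypotheses, there are a coupling of $a$ and $g$ and random closed sets $F_1\subset F_2\subset\cdots$ of zero area such that almost surely the following hold.
\begin{enumerate}[\rm(i)]
\item $S_n^a-S_n^g$ converges uniformly on each $F_m$. Let $f$ denote its limit on $F=\bigcup_mF_m$.
\item Call a path $P:[0,1]\to\T$ \emph{admissible} if it maps each compact subset of $(0,1)$ into some $F_m$. Every geodesic of $D_a$ or $D_g$ between distinct points, run at constant speed, is admissible. For every admissible path,
\[
\len_a(P)=\int_Pe^{\xi f}\dd\len_g,\qquad \len_g(P)=\int_Pe^{-\xi f}\dd\len_a .
\]
In particular, for $x\ne y$, $D_a(x,y)=\min_P\int_Pe^{\xi f}\dd\len_g$ over admissible paths from $x$ to $y$.
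\item $\mu_g(\T\setminus F)=0$, and $M_n^a$ converges weakly to the finite measure $e^{\gamma f}\mu_g$.
\item There is a random $C<\infty$ such that for all $x\ne y$, with $L=\log(4/|x-y|)$,
\[
\Bigl|\log\frac{D_a(x,y)}{D_g(x,y)}\Bigr|\le C\sqrt{L\log L}.
\]
\end{enumerate}
\end{theorem}

Apart from the normalization and the weaker moment assumption, (iii) is the result of \cite{KK,BG}. We include it because the same $f$ governs lengths and areas.

\begin{corollary}\label{cor}
\begin{enumerate}[\rm(a)]
\item Under the coupling of Theorem~\ref{thm:inv}, almost surely every subset of $\T$ has the same Hausdorff dimension for $D_a$ and $D_g$. In particular $(\T,D_a)$ has dimension $d_\gamma$, and a fixed Borel set of Euclidean dimension $s$ has $D_a$-dimension $\xi^{-1}(Q-\sqrt{Q^2-2s})$ almost surely.
\item Fix $x\in\T$ and let $\mathbf e=(1,0)$. As $r\to0$, the function $(z,w)\mapsto D_a(x+rz,x+rw)/D_a(x,x+r\mathbf e)$ converges in law, locally uniformly on $\R^2\times\R^2$, to $D_h(z,w)/D_h(0,\mathbf e)$, where $h$ is a whole-plane GFF.
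\end{enumerate}
\end{corollary}

For example, random signs with $\xi=1/\sqrt6$ (that is, $\gamma=\sqrt{8/3}$) produce a surface of dimension exactly $4$, the dimension of the Brownian map. The metric $D_a$ is nonetheless a new object, and the bound in (iv) cannot be replaced by a constant.

\begin{theorem}[Sharpness]\label{thm:sharp}
The metric $D_a$ almost surely determines $a$. If $a$ is not Gaussian, then the laws of $D_a$ and $D_g$ are mutually singular, and under every coupling $\log(D_a/D_g)$ is almost surely unbounded.
\end{theorem}

The main input for these results does not involve LQG. For $\rho\in\cL$ and continuous $u$, let $e^u\cdot\rho\in\cL$ be the metric in which a path $P$ has length $\int_Pe^u\dd\len_\rho$. Fix exponents $0<\alpha<1<\beta$. Say that $\rho$ is \emph{$(H,r)$-regular} if
\[
\rho(x,y)\le H\max(|x-y|,r)^\alpha\ \text{ for all }x,y,\qquad
\rho(x,y)\ge H^{-1}|x-y|^\beta\ \text{ whenever }|x-y|\ge r .
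\]

\begin{theorem}[Replacement of a block]\label{thm:swap}
Let $\xi>0$ and assume \eqref{eq:moment}. There are $\delta,c,C>0$, depending only on $\xi,\alpha,\beta$ and the law of $a_j$, with the following property. Let $n\ge1$, let $\rho\in\cL$ be deterministic and $(2^{\delta n},2^{-n/2})$-regular, and let $w_j\in[0,1]$. Put
\[
Y=\xi\sum_{j\in J_n}w_ja_j\phi_j,\qquad Z=\xi\sum_{j\in J_n}w_jg_j\phi_j .
\]
Then, under \emph{every} coupling of $a$ and $g$,
\[
\P\bigl(\norm{e^Y\cdot\rho-e^Z\cdot\rho}>2^{-cn}\bigr)\le C2^{-cn}.
\]
\end{theorem}

The fields $Y$ and $Z$ are typically of order one and may be independent, so neither metric need be close to $\rho$. The theorem says that the effect of a block on distances is essentially deterministic and depends on the coefficients only through their first two moments.

We treat the flat torus in the subcritical phase. The critical and supercritical phases of LFPP remain open for these fields, since the upper H\"older bound used here fails there.

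\subsection{Idea of the proof}
A non-Gaussian block cannot be coupled closely to a Gaussian one on all of $\T$. The method of \cite{BG} does give a close coupling on any prescribed set of small area. For the measure this suffices, by an idea of \cite{KK}: the mass lives on thick points, and these can be located from the coarser blocks. Geodesics are harder to follow. They depend on all scales at once, and they may move to wherever the coupling is poor.

Our proof of Theorem~\ref{thm:swap} does not locate the geodesics. A geodesic spends little time in any square of side $2^{-n}$, so the Poincar\'e inequality shows that each distance in $e^Z\cdot\rho$ concentrates around a number. A \emph{short} distance depends only on a small ball. Coupling $Y$ to $Z$ on that ball shows that the same distance in $e^Y\cdot\rho$ concentrates around the same number. This conclusion concerns the law of $Y$ alone. We may therefore use incompatible couplings for different balls and still take a union bound. Finally, a length metric is determined by its short distances.

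Theorem~\ref{thm:exist} follows by replacing the blocks one at a time. The regularity needed at each step comes from a coupling with $\norm{S_n^a-S_n^g}=O(\sqrt{n\log n})$. This procedure also shows that the first $n$ blocks predict the metric up to an exponentially small error. Hence they predict a set of small area that contains all geodesics away from their endpoints. Coupling the next block on that set gives Theorem~\ref{thm:inv}.

Several ingredients come from earlier work. Lemma~\ref{lem:rankone} adapts the Skorokhod embedding argument of \cite{BG}, which draws on \cite{EMZ}. Variance bounds by resampling are central in \cite{DDDF}. The formula for the derivative of a distance under a change of the conformal factor is standard; see \cite{Cai} for the LQG setting. Annular shortcuts that repel geodesics are used in \cite{MQ,FG,CC}. The averaging in the proof of Theorem~\ref{thm:sharp} is modelled on the recovery of the GFF from its measure in \cite{BSS}.

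\subsection{Organization}
Section~\ref{sec:swap} proves Theorem~\ref{thm:swap}. Section~\ref{sec:metric} deduces Theorems~\ref{thm:exist} and~\ref{thm:inv}, and Section~\ref{sec:local} proves Corollary~\ref{cor} and Theorem~\ref{thm:sharp}. The Appendix states the results on the planar LQG metric that we use and transfers them to the torus. The letters $c,C$ denote positive constants that may change between occurrences. They are deterministic unless we say otherwise.

\section{Replacement of a block: Proof of Theorem \ref{thm:swap}}\label{sec:swap}

An \emph{$n$-square} is a closed dyadic square of side $2^{-n}$, and $|K|$ is the area of $K$. We will use that $\#J_n\le C4^n$, that $\norm{\phi_j}\le C2^{-n}$ and $\norm{\nabla\phi_j}\le C$ for $j\in J_n$, and that trigonometric polynomials satisfy
\begin{equation}\label{eq:grad}
\norm{\nabla X_n^b}\le C2^n\norm{X_n^b}.
\end{equation}

\subsection{Tail bounds}

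\begin{lemma}\label{lem:tail}
Let $b_j$ be independent and centered, with $\E b_j^2\le\sigma^2$ and $\E|b_j|^{2+\eta}\le C$. Then
\begin{enumerate}[\rm(i)]
\item $\P\bigl(\norm{X_n^b}>C(\sigma\sqrt n+2^{-cn})\bigr)\le C2^{-cn}$;
\item $\E\norm{X_n^b}^2\le Cn$;
\item $\P(|S_n^b(x)-S_m^b(x)|>t)\le C2^{-cm}+Ce^{-ct^2/n}$ for $x\in\T$, $m\le n$ and $0<t\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:grad}, $\norm{X_n^b}$ is at most twice the maximum of $|X_n^b|$ over a grid of $C4^n$ points. For (ii), symmetrize and condition on $(|b_j|)$. Each grid value is then sub-Gaussian with variance proxy $C4^{-n}\sum_{J_n}b_j^2$, and (ii) follows.

Choose $\kappa\in(0,1)$ with $(2+\eta)(1-\kappa)>2$, so that also $(1+\eta)(1-\kappa)>1$. For $j\in J_n$ let $b_j'=b_j\mathbf 1\{|b_j|\le2^{(1-\kappa)n}\}$. The moment assumption gives
\[
\P(b_j'\ne b_j\text{ for some }j\in J_n)\le C2^{-cn},\qquad \sum_{j\in J_n}|\E b_j'|\,\norm{\phi_j}\le C2^{-cn}.
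\]
The terms $(b_j'-\E b_j')\phi_j(x)$, $j\in J_n$, are bounded by $C2^{-\kappa n}$ and have total variance at most $C\min(\sigma^2,1)$. Bernstein's inequality gives (iii), and with a union bound over the grid it gives (i).
\end{proof}

\subsection{Coupling on a set of small area}
We need a version of \cite[Theorem 1.2]{BG} that is explicit in the size of the variables. For matrices, $\norm\cdot$ is the operator norm.

\begin{lemma}\label{lem:rankone}
Let $v_1,\dots,v_N\in\R^d$ satisfy $|v_i|^2\le s$ and $\norm{\sum_iv_iv_i^T}\le u$, where $s\le u$. Let $b_i$ be independent and centered, with $|b_i|\le M$ and variance $\sigma_i^2$. They can be coupled with independent standard Gaussians $g_i$ so that, for $q\ge2+\log(dN)$, each coordinate of $\sum_i(b_i-\sigma_ig_i)v_i$ has $L^{2q}$ norm at most $Cq^{5/4}Mu^{3/8}s^{1/8}$.
\end{lemma}

\begin{proof}
Skorokhod's embedding gives $b_i=B^i_{\tau_i}$, where the $B^i$ are independent Brownian motions and $\tau_i$ is the exit time of an independent random subinterval of $[-M,M]$. Thus $\E\tau_i=\sigma_i^2$ and $\P(\tau_i>t)\le2e^{-t/M^2}$. Put
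\[
\Gamma_t=\sum_i\mathbf 1\{\tau_i>t\}\,v_iv_i^T,\qquad A_t=\Gamma_t-\E\Gamma_t .
\]
On an extended space there is a Brownian motion $W$ in $\R^d$ with $\sum_ib_iv_i=\int_0^\infty\Gamma_t^{1/2}\dd W_t$ \cite[Lemma 2.1]{BG}. The vector $\int_0^\infty(\E\Gamma_t)^{1/2}\dd W_t$ is Gaussian with covariance $\sum_i\sigma_i^2v_iv_i^T$, so after a further extension it equals $\sum_i\sigma_ig_iv_i$.

For positive semidefinite matrices, $\norm{U^{1/2}-V^{1/2}}^2\le\norm{U-V}$ (\cite[Theorem X.1.1]{Bha}; see also \cite[Lemma 2.2]{BG}). So each coordinate of the difference of the two integrals has quadratic variation at most $\int_0^\infty\norm{A_t}\dd t$. Let $\Theta_t$ be the $L^q$ norm of $\norm{A_t}$. By the Burkholder--Davis--Gundy and Minkowski inequalities, the norm in the statement is at most $C(q\int_0^\infty\Theta_t\dd t)^{1/2}$.

The matrix Bernstein inequality \cite[Theorem 5.4.1]{Ver} gives $\P(\norm{A_t}>x)\le2d\exp(-cx^2/(su+sx))$, and hence $\Theta_t\le Cq\sqrt{su}$. Also $\norm{A_t}\le u\mathbf 1\{\max_i\tau_i>t\}+u\max_i\P(\tau_i>t)$, and hence $\Theta_t\le Cue^{-t/(qM^2)}$. Integrating the geometric mean of these two bounds yields $\int_0^\infty\Theta_t\dd t\le Cq^{3/2}M^2u^{3/4}s^{1/4}$.
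\end{proof}

\begin{proposition}\label{prop:thin}
There is $c_0\in(0,1)$ such that the following holds. Let $K$ be a union of $n$-squares, $\theta=\max(|K|,2^{-n})$ and $w_j\in[0,1]$. The $n$-th blocks of $a$ and $g$ can be coupled so that
\[
\P\Bigl(\sup_K\Bigl|\sum_{j\in J_n}w_j(a_j-g_j)\phi_j\Bigr|>Cn^2\theta^{c_0}\Bigr)\le C2^{-c_0n}.
\]
\end{proposition}

\begin{proof}
Let $M\ge4$ be an integer comparable to $\theta^{-1/32}$, and let $\Lambda$ be the grid of mesh $2^{-n}/M$ in $\T$. Put $v_j=(w_j\phi_j(x))_{x\in\Lambda\cap K}$. Since $\#(\Lambda\cap K)\le C\theta4^nM^2$, we have $|v_j|^2\le C\theta M^2$. The functions $\phi_j$, $j\in J_n$, are orthogonal in $\ell^2(\Lambda)$ with squared norms at most $CM^2$. Therefore $\norm{\sum_jv_jv_j^T}\le CM^2$.

Let $b_j$ be $a_j\mathbf 1\{|a_j|\le M\}$ minus its mean, and let $\sigma_j^2=\E b_j^2$. Apply Lemma~\ref{lem:rankone} with $q=Cn$, and then sample $a$ given $b$. By Markov's inequality and a union bound, with probability at least $1-2^{-n}$,
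\[
\max_{\Lambda\cap K}\Bigl|\sum_jw_j(b_j-\sigma_jg_j)\phi_j\Bigr|\le Cn^{5/4}M^2\theta^{1/8}\le Cn^{5/4}\theta^{1/16}.
\]
The remainders $a_j-b_j$ and $(1-\sigma_j)g_j$ have variance at most $CM^{-\eta}$. By Lemma~\ref{lem:tail}(i), they contribute at most $C(\sqrt nM^{-\eta/2}+2^{-cn})$. By the same lemma and \eqref{eq:grad}, passing from $\Lambda\cap K$ to $K$ costs at most $C\sqrt n/M$. These two bounds fail with probability at most $C2^{-cn}$. Since $2^{-cn}\le\theta^c$, the claim follows.
\end{proof}

\subsection{Two facts about length metrics}

\begin{lemma}\label{lem:length}
\begin{enumerate}[\rm(i)]
\item Let $\rho_1,\rho_2\in\cL$ and $s,\omega>0$. If $|\rho_1-\rho_2|\le\omega s$ at all pairs where $\min(\rho_1,\rho_2)\le s$, then $\norm{\rho_1-\rho_2}\le\omega\,(s+\max_i\norm{\rho_i})$.
\item If $\rho_k\to\rho$ uniformly, with $\rho_k,\rho\in\cL$, and $u_k\to u$ in $C(\T)$, then $e^{u_k}\cdot\rho_k\to e^u\cdot\rho$ uniformly.
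\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut a $\rho_1$-geodesic from $x$ to $y$ into $\lceil\rho_1(x,y)/s\rceil$ pieces of length at most $s$, and use the triangle inequality for $\rho_2$. Then exchange the roles of the metrics.

(ii) Fix $\omega\in(0,1)$, take $s$ small and then $k$ large. If one of the two rescaled distances between $x$ and $y$ is at most $s$, then the geodesics from $x$ to $y$ for all four metrics stay in a ball on which $u$ and $u_k$ are within $\omega$ of $u(x)$. The rescaled distances then differ by at most $C\omega s+o(1)$. Apply (i) and let $\omega\to0$.
\end{proof}

\subsection{Concentration of Gaussian distances}
For a finite signed measure $\nu$ on $\T$,
\begin{equation}\label{eq:energy}
\sum_{j\in J_n}\Bigl(\int\phi_j\dd\nu\Bigr)^2\le C\,|\nu|(\T)\max_{V\text{ an $n$-square}}|\nu|(V).
\end{equation}
Indeed, let $\chi$ be the uniform probability density on a square of side $2^{-n-1}$ centered at $0$. Then $\hat\chi(k)\ge c$ for $|k|<2^n$. By Plancherel's identity, the left side is at most $C4^{-n}\norm{\nu*\chi}_{L^2}^2\le C4^{-n}\norm{\nu*\chi}_{L^1}\norm{\nu*\chi}_{L^\infty}$, which gives \eqref{eq:energy}.

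From now on $\rho,Y,Z$ are as in Theorem~\ref{thm:swap}. Write $H=2^{\delta n}$, $\rho_Y=e^Y\cdot\rho$, $\rho_Z=e^Z\cdot\rho$ and $\bar\rho=\E\rho_Z$.

\begin{lemma}\label{lem:conc}
If $\delta\le\alpha/10$, then for all $x,y\in\T$,
\[
\P\bigl(|\rho_Z(x,y)-\bar\rho(x,y)|>2^{-\alpha n/16}\bigr)\le C2^{-\alpha n/8}.
\]
\end{lemma}

\begin{proof}
The function $\Phi(g)=\rho_Z(x,y)$ is locally Lipschitz on $\R^{J_n}$. Let $\nu$ be the $\rho_Z$-length measure of a $\rho_Z$-geodesic from $x$ to $y$. Using this path as a competitor gives
\[
\Phi(g+t)\le\int\exp\Bigl(\xi\sum_jw_jt_j\phi_j\Bigr)\dd\nu,
\]
with equality at $t=0$. Hence $\partial_j\Phi=\xi w_j\int\phi_j\dd\nu$ wherever the derivative exists.

Regularity gives $\nu(\T)\le e^{\norm Z}H$. The length of a geodesic between its first and last visits to an $n$-square $V$ is at most the diameter of $V$, so $\nu(V)\le e^{\norm Z}H2^{-\alpha n/2}$. By Lemma~\ref{lem:tail}(ii) and Gaussian concentration, $\E e^{2\norm Z}\le e^{C\sqrt n}$. The Gaussian Poincar\'e inequality and \eqref{eq:energy} now give
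\[
\Var\Phi\le Ce^{C\sqrt n}H^22^{-\alpha n/2}\le C2^{-\alpha n/4}.
\]
Chebyshev's inequality completes the proof.
\end{proof}

\subsection{From small balls to the torus}
\begin{proof}[Proof of Theorem \ref{thm:swap}]
We may assume that $n$ is large. Let $c_*>0$ be such that the failure probabilities in Lemma~\ref{lem:tail}(i), Proposition~\ref{prop:thin} and Lemma~\ref{lem:conc} are all at most $C2^{-c_*n}$. Set
\[
R=2^{-\lambda n},\qquad s=R^{\beta+1},\qquad \ell=R^{(\beta+3)/\alpha},\qquad \delta=\lambda c_0/10,
\]
where the constant $\lambda>0$ is so small that
\[
\ell\ge2^{-n/2},\qquad Rs\ge2^{-\alpha n/16},\qquad \ell^{-4}\le2^{c_*n/2}.
\]
Then $\delta\le\alpha/10$ and $H=R^{-c_0/10}$. Under any coupling, the event $G=\{\norm Y,\norm Z\le\log H\}$ has probability at least $1-C2^{-c_*n}$. On $G$, both $\rho_Y$ and $\rho_Z$ are $(H^2,2^{-n/2})$-regular.

Fix a Euclidean $\ell$-net of $\T$ with at most $C\ell^{-2}$ points. On $G$, each point is within distance $H^2\ell^\alpha\le Rs$ of its nearest net point, in both $\rho_Y$ and $\rho_Z$. Call a pair $(x,y)$ of net points \emph{short} if $\rho(x,y)\le3Hs$.

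Fix a short pair. On $G$, its distance in $\rho_Y$ and in $\rho_Z$ is at most $3H^2s<H^{-2}R^\beta$. So the geodesics of both metrics from $x$ to $y$ stay in the Euclidean ball $B(x,R)$. Apply Proposition~\ref{prop:thin} to the union of the $n$-squares that meet this ball, for which $\theta\le CR^2$. We obtain a coupling in which $|Y-Z|\le R^{c_0}$ on the ball with probability at least $1-C2^{-c_*n}$. When this event and $G$ occur, $|\rho_Y(x,y)-\rho_Z(x,y)|\le6H^2R^{c_0}s$. Combining this with Lemma~\ref{lem:conc},
\begin{equation}\label{eq:short}
\P\bigl(|\rho_Y(x,y)-\bar\rho(x,y)|>7H^2R^{c_0}s\bigr)\le C2^{-c_*n}.
\end{equation}
This estimate involves only the law of $a$. By Lemma~\ref{lem:conc}, it also holds with $Z$ in place of $Y$.

Now take any coupling. There are at most $C2^{c_*n/2}$ short pairs. So with probability at least $1-C2^{-c_*n/2}$, the event $G$ occurs and $|\rho_Y-\rho_Z|\le14H^2R^{c_0}s$ at every short pair. On this event, let $x,y$ be any points with $\min(\rho_Y,\rho_Z)(x,y)\le s$. Their nearest net points have $\rho$-distance at most $H(s+2Rs)$, so they form a short pair. Therefore
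\[
|\rho_Y(x,y)-\rho_Z(x,y)|\le14H^2R^{c_0}s+4Rs\le18H^2R^{c_0}s .
\]
Lemma~\ref{lem:length}(i) gives $\norm{\rho_Y-\rho_Z}\le36H^4R^{c_0}=36R^{3c_0/5}$, as required.
\end{proof}

\section{Application to the metric: Proofs of Theorems \ref{thm:exist} and \ref{thm:inv}}\label{sec:metric}

Fix $\gamma\in(0,2)$ and exponents $0<\alpha<\min(1,\xi(Q-2))$ and $\beta>\max(1,\xi(Q+2))$. Choose $\delta$ and $c_1\le\alpha/2$ so that Theorem~\ref{thm:swap} holds with $c=c_1$, both for the law of $a$ and for the Gaussian law. We abbreviate $(2^{\delta n},2^{-n/2})$-regular to \emph{$n$-regular}. The following facts about the Gaussian metric are derived from the literature in the Appendix.

\begin{proposition}\label{prop:gauss}
\begin{enumerate}[\rm(G1)]
\item $D_g^\eps$ converges uniformly in probability to some $D_g\in\cL$. Near any given point, $D_g$ agrees with $e^{\xi u}\cdot D_h$, for a whole-plane GFF $h$ and a random smooth function $u$.
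\item $\P(D_g\text{ is not $(t,0)$-regular})\le Ct^{-c}$, and
\[
\lim_{t\to\infty}\limsup_{\eps\to0}\P\bigl(D_g^\eps\text{ is not $(t,\eps^{2/3})$-regular}\bigr)=0 .
\]
\item Let $x\in\T$ and let $r$ be small. With probability at least $1-r^c$, there is $s\in[r^2,r]$ such that any two points of $\partial B(x,s)$ are joined by a path in $B(x,r)$ of $D_g$-length at most $D_g(x,\partial B(x,s))$.
\end{enumerate}
\end{proposition}

\subsection{Hybrid metrics and a local coupling}
Call a coupling of $a$ and $g$ \emph{adapted} if there is a filtration $(\cF_n)$ such that the $n$-th blocks of $a$ and $g$ are $\cF_n$-measurable and each of them, separately, is independent of $\cF_{n-1}$. The independent coupling is an example. Define
\[
\Delta_n=S_n^a-S_n^g,\qquad D_n=e^{\xi\Delta_n}\cdot D_g .
\]
Thus $D_n$ uses the first $n$ blocks of $a$ and the later blocks of $g$. Indeed, by Lemma~\ref{lem:length}(ii), $e^{-\xi S_n^g}\cdot D_g$ is the limit of LFPP for $h_g-S_n^g$, so it is a function of the blocks of $g$ after the $n$-th. In an adapted coupling, these are independent of $\cF_n$. Consequently \emph{the joint law of $D_n$ and the first $n$ blocks of $a$ is the same in all adapted couplings}.

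\begin{lemma}\label{lem:local}
Let $R$ be small, $m=\lfloor\frac14\log_2(1/R)\rfloor$ and $m\le n\le\log^2(1/R)$. Let $\Lambda\subset\T$ have at most $\log^5(1/R)$ points. There is an adapted coupling in which, with probability at least $1-R^c$,
\[
|\Delta_n(y)-\Delta_m(x)|\le R^c\qquad\text{for all }x\in\Lambda,\ y\in B(x,R).
\]
\end{lemma}

\begin{proof}
Take the first $m$ blocks of $a$ and $g$ independent. Since $\E\norm{\nabla\Delta_m}\le C4^m\le CR^{-1/2}$, we have $R\norm{\nabla\Delta_m}\le R^{1/4}$ with probability at least $1-CR^{1/4}$. For each $m<l\le n$, independently, couple the $l$-th blocks by Proposition~\ref{prop:thin} on the $l$-squares that meet one of the balls. Here $\theta\le C2^{-m}\log^5(1/R)$. Both the errors and the failure probabilities sum to at most a positive power of $R$. Take the later blocks independent.
\end{proof}

Say that $x$ is \emph{$r$-shielded} for $\rho\in\cL$ if there is $s\in[r^2,r]$ with
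\[
\diam_\rho\partial B(x,s)\le\tfrac32\,\rho(x,\partial B(x,s)).
\]
A geodesic with both endpoints outside $B(x,r)$ cannot pass through such a point. Put $r_n=2^{-c_1n/(8\beta)}$. For large $n$ and every $x$,
\begin{equation}\label{eq:shield}
\P(x\text{ is not $r_n$-shielded for }D_{n-1})\le C2^{-cn}.
\end{equation}
To see this, compute the probability in the coupling of Lemma~\ref{lem:local} with $R=r_n$ and $\Lambda=\{x\}$. If the event in (G3) occurs and $\xi\Delta_{n-1}$ oscillates by at most $\log\frac32$ on $B(x,r_n)$, then $x$ is shielded.

\subsection{The global coupling}\label{sec:global}
Let $g'$ be a further i.i.d.\ Gaussian sequence. We build $a$ and $g$ block by block, and let $\cF_n$ be generated by $g'$ and the first $n$ blocks of $a$ and $g$. For $b\in\{a,g\}$, the $\cF_n$-measurable metric
\[
\widehat D_n^b=e^{\xi(S_n^b-S_n^{g'})}\cdot D_{g'}
\]
will serve as a prediction of $D_b$. Let $A$ be a large constant and $m(n)=\lfloor n^{1/4}\rfloor$. For $n$ below a large constant, put $K_n=\emptyset$. Otherwise let $K_n$ be the union of the $n$-squares whose center $x$ satisfies at least one of the following, for $b=a$ or $b=g$:
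\begin{enumerate}[(K1)]
\item $|S^b_{n-1}(x)-S^b_{m(n)}(x)|>A\sqrt{n\log n}$;
\item $x$ is not $r_n$-shielded for $\widehat D^b_{n-1}$.
\end{enumerate}
The set $K_n$ is $\cF_{n-1}$-measurable and takes finitely many values. Given $\cF_{n-1}$, sample the $n$-th blocks from the coupling of Proposition~\ref{prop:thin} with $K=K_n$ and $w_j=1$. We call the result the \emph{global coupling}. It is adapted, and each of $a$ and $g$ is independent of $g'$.

\begin{lemma}\label{lem:global}
In the global coupling:
\begin{enumerate}[\rm(a)]
\item almost surely $|K_n|\to0$, $\sup_{K_n}|X_n^a-X_n^g|=O(n^{-2})$ and $\norm{X_n^g}=O(\sqrt n)$;
\item almost surely $\norm{\Delta_n}+\sup_{\T\setminus K_n}|S^g_{n-1}|=O(\sqrt{n\log n})$;
\item $\sum_n\P(\norm{\Delta_n}>tn)<\infty$ for every $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:tail}(iii) bounds the probability of (K1). The estimate \eqref{eq:shield}, applied to the independent pair $(b,g')$, bounds that of (K2). For $A$ large they give $\E|K_n|\le Cn^{-10-4/c_0}$. Let $G_n$ be the event that
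\[
|K_n|\le n^{-4/c_0},\qquad \sup_{K_n}|X_n^a-X_n^g|\le Cn^{-2},\qquad \norm{X_n^a}+\norm{X_n^g}\le C\sqrt n .
\]
By Markov's inequality, Proposition~\ref{prop:thin} and Lemma~\ref{lem:tail}(i), $\P(G_n^c)\le Cn^{-10}$. This proves (a).

Let $n$ be large and $W_n=\sum_{l\le m(n)}(\norm{X_l^a}+\norm{X_l^g})$. Suppose that $G_l$ occurs for all $m(n)<l\le n$, which fails with probability at most $Cn^{-2}$. For $l$ in this range, \eqref{eq:grad} shows that $S^b_{l-1}$ oscillates by at most $C(W_n+\sqrt n)$ on each $l$-square. Also $\norm{S^b_{m(l)}}\le W_n$. By (K1), for $b\in\{a,g\}$,
\begin{equation}\label{eq:outside}
\sup_{\T\setminus K_l}|S_{l-1}^b|\le C\bigl(W_n+\sqrt{n\log n}\bigr).
\end{equation}
Given $x$, let $l$ be the largest index in $(m(n),n]$ with $x\notin K_l$. The later blocks change $\Delta_l(x)$ by at most $C\sum_ii^{-2}$, so $|\Delta_n(x)|\le|\Delta_{l-1}(x)|+C\sqrt n$. If there is no such index, then $|\Delta_n(x)|\le W_n+C$. In both cases \eqref{eq:outside} gives
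\[
\norm{\Delta_n}\le C\bigl(W_n+\sqrt{n\log n}\bigr).
\]
Almost surely $W_n=O(n^{3/8})$, which proves (b). By Lemma~\ref{lem:tail}(ii), $\E W_n^2\le Cn^{3/4}$, and Chebyshev's inequality proves (c).
\end{proof}

\subsection{Convergence}
Set $u_0=u$ for mollifications, and $D_g^0=D_g$. For $\eps\ge0$ and $0\le k\le n$, let
\[
D^\eps_{k,n}=e^{\xi(\Delta_n-\Delta_k)_\eps}\cdot D_g^\eps,
\qquad\text{and for $k<n$,}\qquad
\rho^\eps_{k,n}=e^{-\xi(X_n^g)_\eps}\cdot D^\eps_{k,n-1}.
\]
Here $\Delta_0=0$, so $D^0_{0,n}=D_n$. The metric $\rho^\eps_{k,n}$ omits the $n$-th block. Rescaling it by $e^{\xi(X_n^g)_\eps}$ gives $D^\eps_{k,n-1}$, and rescaling it by $e^{\xi(X_n^a)_\eps}$ gives $D^\eps_{k,n}$. It is determined by $\cF_{n-1}$ and the blocks of $g$ after the $n$-th. In an adapted coupling, conditioning on these data changes the law of neither $n$-th block. So Theorem~\ref{thm:swap}, with $w_j=e^{-\pi^2\eps^2|j|^2}$, gives
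\begin{equation}\label{eq:step}
\P\bigl(\rho^\eps_{k,n}\text{ is $n$-regular and }\norm{D^\eps_{k,n}-D^\eps_{k,n-1}}>2^{-c_1n}\bigr)\le C2^{-c_1n},
\end{equation}
uniformly in $\eps$, $k$ and the adapted coupling. Mollification does not increase supremum norms. Hence $\rho^\eps_{k,n}$ is $n$-regular whenever, for some $t$,
\begin{equation}\label{eq:reg}
D_g^\eps\text{ is $(t,2^{-n/2})$-regular}\quad\text{and}\quad t\,e^{\xi(\norm{\Delta_{n-1}}+\norm{\Delta_k}+\norm{X_n^g})}\le2^{\delta n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:exist} and of Theorem \ref{thm:inv}(iv)]
\textbf{Step 1: the hybrids converge.}
Let $p_n$ be the probability that $\rho^0_{0,n}$ is not $n$-regular. It is the same in all adapted couplings. Computing it in the global coupling, by \eqref{eq:reg}, (G2) and Lemmas~\ref{lem:global}(c) and~\ref{lem:tail}(i), we find $\sum_np_n<\infty$. By \eqref{eq:step} and the Borel--Cantelli lemma, $D_n$ converges uniformly almost surely in every adapted coupling.

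In the independent coupling, for every $n$, the limit is a function of $a$ and the blocks of $g$ after the $n$-th. By Kolmogorov's zero-one law, applied conditionally on $a$, it is a function $D_a$ of $a$ alone. Choose $C(\T\times\T)$-valued functions $\Psi_n$ of the first $n$ blocks of $a$ that tend to $D_a$ in probability. Then $\norm{D_n-\Psi_n}\to0$ in probability, and the law of this norm is the same in all adapted couplings. So the limit is $D_a$ in all of them. Moreover,
\begin{equation}\label{eq:rate}
\norm{D_n-D_a}=O(2^{-c_1n})\ \text{ a.s.},\qquad
\P\bigl(\norm{D_n-D_a}>C2^{-c_1n}\bigr)\le\sum_{l>n}\bigl(p_l+C2^{-c_1l}\bigr).
\end{equation}

\textbf{Step 2: the limit is a metric.}
For the rest of the proof, use the global coupling. We have $|\log(D_n/D_g)|\le\xi\norm{\Delta_n}=O(\sqrt{n\log n})$. Given $x\ne y$, let $L=\log(4/|x-y|)$ and $n=\lceil C'L\rceil$, where $C'$ is a large random constant. By (G2) and \eqref{eq:rate}, $C'$ can be chosen independently of $x,y$ so that $D_n(x,y)\ge2\norm{D_n-D_a}$. Then
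\[
\Bigl|\log\frac{D_a(x,y)}{D_g(x,y)}\Bigr|\le\xi\norm{\Delta_n}+\log2,
\]
which is Theorem~\ref{thm:inv}(iv). In particular, almost surely, for $b\in\{a,g\}$ and all sufficiently close $x,y$,
\begin{equation}\label{eq:holder}
|x-y|^{2\beta}\le D_b(x,y)\le|x-y|^{\alpha/2}.
\end{equation}
Thus $D_a$ is a metric inducing the usual topology. It is a uniform limit of length metrics, so it has approximate midpoints. Hence $D_a\in\cL$.

\textbf{Step 3: LFPP converges.}
Let $N=\lfloor\frac43\log_2(1/\eps)\rfloor$, so that $\eps^{2/3}\le2^{-n/2}$ for $n\le N$. We have
\[
\E\norm{(h_a-h_g-\Delta_N)_\eps}\le C\sum_{|j|\ge2^N}e^{-\pi^2\eps^2|j|^2}\longrightarrow0 .
\]
So $D_a^\eps/D^\eps_{0,N}\to1$ in probability, uniformly over pairs of distinct points. Next, by (G2) and Lemma~\ref{lem:global}, the probability that \eqref{eq:reg} holds with $k=0$ for all $m<n\le N$ tends to one as $\eps\to0$ and then $m\to\infty$. Summing \eqref{eq:step} over these $n$,
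\[
\lim_{m\to\infty}\limsup_{\eps\to0}\P\bigl(\norm{D^\eps_{0,N}-D^\eps_{0,m}}>C2^{-c_1m}\bigr)=0 .
\]
For fixed $m$, (G1) and Lemma~\ref{lem:length}(ii) give $D^\eps_{0,m}\to D_m$ in probability. Since $D_m\to D_a$, we conclude that $D_a^\eps\to D_a$ in probability.
\end{proof}

The replacement can also be run backwards. In the global coupling, almost surely \eqref{eq:reg} holds with $\eps=0$ for all large $k$ and all $n>k$. Also $D^0_{k,k}=D_g$, while $D^0_{k,n}\to e^{-\xi\Delta_k}\cdot D_a$ as $n\to\infty$ by Lemma~\ref{lem:length}(ii). Summing \eqref{eq:step} over $n>k$ therefore gives
\begin{equation}\label{eq:reverse}
\norm{e^{-\xi\Delta_k}\cdot D_a-D_g}\longrightarrow0\quad\text{in probability as }k\to\infty .
\end{equation}

\subsection{Lengths and areas}
\begin{proof}[Proof of Theorem \ref{thm:inv}(i)--(iii)]
Use the global coupling and put $F_m=\bigcap_{n\ge m}K_n$. By Lemma~\ref{lem:global}(a), these closed sets have zero area and (i) holds. In this proof, constants may be random.

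\textbf{Geodesics are admissible.}
Let $b\in\{a,g\}$. Applying \eqref{eq:rate} to the independent pair $(b,g')$ gives $\norm{\widehat D^b_{n-1}-D_b}=O(2^{-c_1n})$ almost surely. Let $n$ be large and $y\notin K_n$, and let $x$ be the center of an $n$-square containing $y$. Then $x$ is $r_n$-shielded for $\widehat D^b_{n-1}$, with some radius $s\in[r_n^2,r_n]$, and $y\in B(x,s)$. By \eqref{eq:holder},
\[
\ell:=D_b(x,\partial B(x,s))\ge r_n^{4\beta}=2^{-c_1n/2},\qquad D_b(x,y)\le2^{-c_1n}.
\]
Hence $\diam_{D_b}\partial B(x,s)\le(\frac32+o(1))\ell$ and $D_b(y,\partial B(x,s))\ge(1-o(1))\ell$, uniformly in $y$.

Suppose that a $D_b$-geodesic passes through $y$ and has both endpoints outside $B(y,2r_n)$. It meets $\partial B(x,s)$ before and after $y$, at two points whose distance is at least $(2-o(1))\ell$. This contradicts the diameter bound. So for all large $n$, every point of a geodesic at Euclidean distance at least $2r_n$ from its endpoints lies in $K_n$. Geodesics are injective and $r_n\to0$, so they are admissible.

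\textbf{Lengths.}
It suffices to treat a path $P$ contained in one $F_m$. On such a path, $\Delta_n\to f$ uniformly and $f$ is continuous. The length of a fixed path is lower semicontinuous under pointwise convergence of metrics. Since $D_n\to D_a$,
\[
\len_a(P)\le\liminf_n\int_Pe^{\xi\Delta_n}\dd\len_g=\int_Pe^{\xi f}\dd\len_g .
\]
Along a subsequence, \eqref{eq:reverse} holds almost surely, and the same argument gives $\len_g(P)\le\int_Pe^{-\xi f}\dd\len_a$. So the two lengths are finite together. Both inequalities apply to every subpath. When the lengths are finite, they say that $\mathrm d\len_a\le e^{\xi f}\dd\len_g\le\mathrm d\len_a$ as measures along $P$. This proves (ii).

\textbf{Areas.}
Let $U_l=\T\setminus K_l$. Since $\Var S_n^g(x)=n\log2+O(1)$, Lemma~\ref{lem:global}(b) gives $M^g_{l-1}(U_l)\le2^{-\gamma^2l/2+o(l)}$. The open set $U_l$ is $\cF_{l-1}$-measurable, so $(M_n^g(U_l))_{n\ge l-1}$ is a nonnegative martingale. It exceeds $l^2$ times its initial value with probability at most $l^{-2}$. Write $M_\infty^g=\mu_g$. By the Borel--Cantelli lemma and the portmanteau theorem, almost surely
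\begin{equation}\label{eq:mass}
M_n^g(U_l)\le C2^{-\gamma^2l/4}\qquad\text{for all }l\ge1\text{ and }l\le n\le\infty .
\end{equation}
In particular $\mu_g(\T\setminus F)=0$.

Write $\Delta_\infty=f$. For $n\le\infty$, partition $\T$ (or $F$, if $n=\infty$) according to the largest $l\le n$ with $x\in U_l$. By Lemma~\ref{lem:global}, on the $l$-th part we have $|\Delta_m|\le Cl^{2/3}$ for all $m\le n$, and $|\Delta_n-\Delta_m|\le C/m$ for $l\le m\le n$. So by \eqref{eq:mass}, for $m\le n\le\infty$,
\[
\int\bigl|e^{\gamma\Delta_n}-e^{\gamma\Delta_m}\bigr|\dd M_n^g
\le C\sum_{l\ge1}\Bigl(\frac1m+\mathbf 1\{l>m\}\Bigr)e^{Cl^{2/3}}2^{-\gamma^2l/4}.
\]
The right side does not depend on $n$ and tends to zero as $m\to\infty$. For fixed $m$, $e^{\gamma\Delta_m}M_n^g\to e^{\gamma\Delta_m}\mu_g$ weakly. Since $M_n^a=e^{\gamma\Delta_n}M_n^g$, (iii) follows.
\end{proof}

\section{Local structure: Proofs of Corollary \ref{cor} and Theorem \ref{thm:sharp}}\label{sec:local}

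\subsection{Dimensions and blow-ups}
We begin with a comparison at small scales. Let $r\to0$, and put $L=\log(1/r)$ and $R=r^{\alpha/(2\beta)}$. Let $n$ be the smallest integer with $2^{-c_1n}\le r^{3\beta}$. Given a set $\Lambda$ of at most $L^4$ points, take the coupling and the index $m$ of Lemma~\ref{lem:local}. For fixed $t$, with probability tending to one,
\begin{equation}\label{eq:zoom}
D_a(y,z)=(1+o(1))\,e^{\xi\Delta_m(x)}D_g(y,z)+o(r^{2\beta}),\qquad D_a(x,x+r\mathbf e)\ge r^{2\beta},
\end{equation}
uniformly over $x\in\Lambda$ and $y,z\in B(x,tr)$. Indeed, by (G2), $D_g(y,z)=O(r^\alpha)$, while $D_g(y,\partial B(x,R))$ is at least of order $r^{\alpha/2}$. Inside $B(x,R)$, lengths in $D_n$ are $(1+o(1))e^{\xi\Delta_m(x)}$ times lengths in $D_g$. So the geodesics of both metrics from $y$ to $z$ stay in this ball, and their lengths have that same ratio. Now use \eqref{eq:rate} and \eqref{eq:holder}.

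\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem~\ref{thm:inv}(iv) and (G2), $D_a=D_g^{1+o(1)}$ uniformly at small distances. So Hausdorff dimensions agree. Gwynne and Pfeffer \cite{GP} proved the stated values for the planar metric $D_h$, and (G1) transfers them to $D_g$. This proves (a).

For (b), take $\Lambda=\{x\}$ in \eqref{eq:zoom}. The factor $e^{\xi\Delta_m(x)}$ cancels in the ratio, so it suffices to treat $D_g$. For $D_g$ the claim follows from (G1), since $u$ is continuous and the law of $D_h$ is scale invariant up to a random multiplicative constant.
\end{proof}

\subsection{Recovering the field}\label{sec:sharp}
Fix a real trigonometric polynomial $\psi$ with mean zero. Keep $L$ and $R$ as above, let $M=\lfloor L^2\rfloor$, and let $\Lambda$ be the grid of mesh $1/M$. Define
\[
\sigma=M^{-2}\sum_{x\in\Lambda}\psi(x)\delta_x,\qquad T_r(\rho)=\xi^{-1}\int\log\rho(x,x+r\mathbf e)\,\sigma(\mathrm dx).
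\]

\begin{lemma}\label{lem:recover}
For $b\in\{a,g\}$, $T_r(D_b)\to\langle h_b,\psi\rangle$ in probability as $r\to0$.
\end{lemma}

\begin{proof}
Call the $l$-th block \emph{low} if $2^l\le M/2$, and \emph{high} otherwise. For small $r$ we have $\sigma(\T)=0$, $\int\phi_j\dd\sigma=\int\phi_j\psi$ in low blocks, and $\int\phi_j\psi=0$ in high blocks.

First let $\Phi=T_r(D_g)-\langle h_g,\psi\rangle$. Let $H\ge1$ be minimal such that $D_g$ is $(H,0)$-regular. By (G2), $\log H$ has all moments, so $\Phi\in L^2$. Stationarity gives $\E\Phi=0$. The Efron--Stein and one-dimensional Poincar\'e inequalities give $\Var\Phi\le\E\sum_j(\partial_j\Phi)^2$. As in Lemma~\ref{lem:conc},
\[
\partial_j\Phi=\int\phi_j\dd\nu-\int\phi_j\psi,\qquad \nu=M^{-2}\sum_{x\in\Lambda}\psi(x)\nu_x,
\]
where $\nu_x$ is the length measure of a geodesic from $x$ to $x+r\mathbf e$, normalized to have mass one. It gives each $l$-square mass at most $q_l=\min(1,CH^22^{-\alpha l}r^{-\beta})$, and $\sum_lq_l\le C(L+\log H)$. So \eqref{eq:energy} always gives $\sum_j(\partial_j\Phi)^2\le C(L+\log H)$.

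With probability $1-O(r^c)$ we have $H\le r^{-\alpha/8}$, and then each $\nu_x$ is supported in $B(x,R)$. In that case the low blocks contribute at most $CM^2R^2$ to $\sum_j(\partial_j\Phi)^2$. For a high block $l$, each $l$-square meets boundedly many of the balls, so by \eqref{eq:energy} the block contributes at most $CM^{-2}q_l$. Altogether $\Var\Phi\le C(M^2R^2+LM^{-2}+Lr^c)\to0$. This proves the Gaussian case.

The law of $T_r(D_a)-\langle h_a,\psi\rangle$ does not depend on the coupling, so we may use that of \eqref{eq:zoom}. There,
\[
T_r(D_a)-T_r(D_g)-\int\Delta_m\dd\sigma\longrightarrow0\quad\text{in probability.}
\]
For $b\in\{a,g\}$, only the high blocks $l\le m$ contribute to $\int S_m^b\dd\sigma-\langle h_b,\psi\rangle$. By \eqref{eq:energy}, its second moment is at most $CmM^{-2}\to0$. The claim for $a$ thus follows from the claim for $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
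Choose $r_k\to0$ along which Lemma~\ref{lem:recover} holds almost surely, for both laws and for all finite rational combinations $\psi$ of the $\phi_j$. Taking $\psi=\phi_j$ gives a single Borel map that almost surely sends $D_a$ to $a$ and $D_g$ to $g$. If $a$ is not Gaussian, the laws of the sequences $a$ and $g$ are mutually singular, and hence so are those of the metrics.

Now take any coupling of the metrics, and thus of $a$ and $g$. On the event that $|\log(D_a/D_g)|\le t$, the Cauchy--Schwarz inequality gives $|\langle h_a-h_g,\psi\rangle|\le\xi^{-1}t\norm\psi_{L^2}$ for all these $\psi$. So $h_a-h_g\in L^2$ on this event. On the other hand, the empirical distributions of the $n$-th blocks converge almost surely to the laws of $a_j$ and $g_j$. Therefore
\[
\liminf_n\frac1{\#J_n}\sum_{j\in J_n}(a_j-g_j)^2
\]
is at least the squared Wasserstein-$2$ distance between these laws, which is positive. Hence $\sum_j|j|^{-2}(a_j-g_j)^2=\infty$, that is, $h_a-h_g\notin L^2$ almost surely.
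\end{proof}

\section{Appendix}

Here we prove Proposition~\ref{prop:gauss}. Let $h$ be a whole-plane GFF with average zero on the unit circle. Write $D_h^\eps$ for planar LFPP divided by $\mathfrak a_\eps$, $D(\cdot,\cdot\,;U)$ for distances along paths in $U$, and $\mathbb A(s,t)=\{s<|z|<t\}$. We use four published results.

\begin{enumerate}[(P1)]
\item \cite[Theorems 1.1 and 1.2]{GM21}. For a bounded continuous function $u$, possibly random, $D^\eps_{h+u}\to e^{\xi u}\cdot D_h$ in probability, locally uniformly. The length metric $D_h$ induces the Euclidean topology. For open $U$, $D_h(\cdot,\cdot\,;U)$ is determined by $h|_U$. For fixed $r,z$, almost surely $D_h(r\cdot+z,r\cdot+z)=r^{\xi Q}D_{h(r\cdot+z)}$.
\item \cite[Proposition 3.18]{DFGPS}. Let $0<\alpha<\xi(Q-2)$ and $\beta>\xi(Q+2)$. With probability $1-O(t^{-c})$, we have $|z-w|^\beta\le D_h(z,w)\le|z-w|^\alpha$ for all $z,w$ in a given compact set with $|z-w|\le1/t$.
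\item \cite[Theorems 1.8 and 1.11]{DG23}. We have $\mathfrak a_\eps=\eps^{1-\xi Q+o(1)}$. Let $\zeta\in(0,1)$, write $V^+$ for the $\eps^{1-\zeta}$-neighborhood of a point or set $V$, and let $U$ be bounded, open and connected. There is $C$ such that, with probability tending to one, for all $z,w\in U$,
\[
D_h^\eps(z^+,w^+;U^+)\le CD_h(z,w;U),\qquad D_h(z^+,w^+;U^+)\le CD_h^\eps(z,w;U).
\]
\item \cite[Lemma 3.1]{GM20}. Let $0<s_1<s_2<1$ and $p>0$, and let $t_{k+1}\le s_1t_k$. Suppose that the event $G_k$ has probability at least $p$ and is determined by $h$ on $\mathbb A(s_1t_k,s_2t_k)$, modulo additive constants. Then none of $G_1,\dots,G_k$ occurs with probability at most $Ce^{-ck}$, where $c,C$ depend only on $p,s_1,s_2$.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
\textbf{Charts.}
Cover $\T$ by finitely many balls $B(x_i,\frac1{32})$. On $B(x_i,\frac14)$, viewed as a planar ball, each of $h_g$ and $h$ is a zero-boundary GFF plus a harmonic Gaussian function. Couple them with the same zero-boundary part, using a separate copy of $h$ for each $i$. Multiplying the harmonic difference by a cutoff, we obtain a smooth compactly supported $u$ with $h_g=h+u$ on $B(x_i,\frac15)$. Its $C^1$ norm has Gaussian tails. The tempered distribution $h_g-h-u$ on $\R^2$ vanishes on this ball, so
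\begin{equation}\label{eq:chart}
(h_g)_\eps-(h+u)_\eps\longrightarrow0\quad\text{uniformly on }B(x_i,\tfrac16).
\end{equation}

Let $U=B(x_i,\frac18)$ and $z,w\in B(x_i,\frac1{16})$, and work on the event in (P2) with $t$ large. If $|z-w|\le t^{-2\beta/\alpha}$, then a $D_h$-geodesic from $z$ to $w$ stays within distance $1/t$ of $z$. Subdividing a segment, we get
\begin{equation}\label{eq:planar}
D_h(z,w;U)\le t^C|z-w|^\alpha,\qquad D_h(z,\partial B(z,s))\ge\min(s,1/t)^\beta
\end{equation}
for all $z,w\in B(x_i,\frac1{16})$ and $s>0$.

\textbf{Regularity of LFPP.}
Take $\zeta=\alpha/4$ in (P3). The usual Gaussian union bound gives $\max_{U^+}h_\eps\le(2+o(1))\log(1/\eps)$ with probability tending to one. A segment in $U^+$ of Euclidean length $\eps^{1-\zeta}$ then has $D_h^\eps$-length at most $\eps^{\xi(Q-2)-\zeta-o(1)}\le\eps^{2\alpha/3}$. With \eqref{eq:chart}, \eqref{eq:planar} and the first inequality in (P3), this gives the upper bound for $D_g^\eps$ in (G2). For the lower bound, stop a path from $x$ to $y$ when it first reaches distance $\min(|x-y|,\frac1{32})$ from $x$. Then apply the second inequalities in (P3) and \eqref{eq:planar}, noting that $\eps^{1-\zeta}=o(\eps^{2/3})$.

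\textbf{Convergence.}
By this regularity and (P1), for small $s$ and with high probability, geodesics of $D_g^\eps$ or $D^\eps_{h+u}$ that start in $B(x_i,\frac1{32})$ and have length at most $3s$ stay in $U$. So by \eqref{eq:chart} and (P1), $D_g^\eps-e^{\xi u}\cdot D_h\to0$ uniformly over pairs that start in this ball and are at distance at most $2s$ in either metric. Lemma~\ref{lem:length}(i) shows that $D_g^\eps$ is Cauchy in probability. The limit $D_g$ is positive off the diagonal, has approximate midpoints, and agrees locally with $e^{\xi u}\cdot D_h$. This proves (G1). The tail bound in (G2) follows from \eqref{eq:planar} and $\P(\norm u>\log t)\le C/t$.

\textbf{Shortcuts.}
By stationarity we may take $x=x_i=0$. Let $G(s)$ be the event
\[
\sup_{y,z\in\partial B(0,s)}D_h\bigl(y,z;\mathbb A(s/2,2s)\bigr)<\tfrac12D_h\bigl(\partial B(0,s/8),\partial B(0,s/4)\bigr).
\]
By (P1), it is determined by $h$ on $\mathbb A(s/16,2s)$ modulo constants, and its probability does not depend on $s$. Adding to $h$ a large multiple of a smooth bump, equal to one on $\mathbb A(s/8,s/4)$ and supported in $\mathbb A(s/16,s/2)$, makes the right side large and leaves the left side unchanged. So $G(s)$ has positive probability, by the Cameron--Martin theorem.

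Apply (P4) to the events $G(64^{-k}r)$. With probability at least $1-Cr^c$, one of them occurs with $k\ge1$ and $64^{-k}r\ge r^2$. Also, with probability at least $1-Cr$, $\xi u$ oscillates by at most $\log2$ on $B(0,r)$. Together these events imply the event in (G3).
\end{proof}

\end{document}
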